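\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,fullpage}
\usepackage[noend]{algorithmic}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caQ}{\mathcal{Q}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\op}{\mathrm{op}}

\title{Dimension-Free Testing of Local Homomorphisms on Finite Groups,\\ and Stable Groups with Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

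\begin{document}
\maketitle

\begin{abstract}
We study testing matrix-valued functions on finite groups when the dimension $d$ of the matrices is unbounded.
Call a function from $\SL_n(\bbF_q)$ to the unitary group $U(d)$ a \emph{local homomorphism} if it is multiplicative on every subgroup generated by two of the $n$ cyclically arranged diagonal $\SL_2$ blocks.
For $n\geq 8$ and all large $q$, we show that a function satisfying these identities up to $\delta$ in the Frobenius norm is within $O(\delta)$ of a function that satisfies them exactly in dimension $d+O(\delta^2)$.
The constants do not depend on $d$, $q$ or $\delta$.
This gives a tolerant tester with $O(1/\epsilon^2)$ queries.
Local homomorphisms are the representations of an infinite group, and we obtain two consequences.
First, the residually finite property (T) group $\SL_n(\bbF_q[t,t^{-1}])$ is flexibly stable, with linear rate, both in the Hilbert--Schmidt norm and in permutations.
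Second, its finite central extension $\St_n(\bbF_q[t,t^{-1}])$ is not hyperlinear.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{tester} reads a few values of a function $f$ and must tell functions having a given property from functions that are far from having it.
The classical example is the homomorphism test, which checks $f(x)f(y)=f(xy)$ at a random pair~\cite{BLR,BCLR}.
Oono and Yoshida~\cite{OY} studied such questions for complex- and matrix-valued functions on arbitrary finite groups, measuring distance in the $L_2$ norm.
They tested homomorphisms and unitary equivalence, and treated the dimension $d$ of the matrices as a constant.
We ask what can be tested when $d$ is unbounded.

For homomorphisms on one finite group, Gowers and Hatami~\cite{GH} gave the answer.
An approximate unitary representation is close to an exact one of slightly larger dimension, with bounds independent of $d$.
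The next case is that of a function required to be multiplicative on several overlapping subgroups.
Each subgroup can be corrected separately, but the corrections disagree on the overlaps, and repairing one overlap disturbs the others.
The exact solutions are the representations of the amalgam of the subgroups.
This amalgam is usually infinite, so there is no group to average over.
A dimension-free correction theorem for it is known as \emph{flexible stability}.
Whether infinite groups with Kazhdan's property (T), such as lattices of higher rank, can be flexibly stable is a central question about this notion~\cite{BL,BB,Dogon,GT}.
We answer it positively for a natural family.

\paragraph{Testing local homomorphisms:}
Fix $n\geq 8$.
Hidden constants depend only on $n$, except in Section~\ref{sec:infinite}.
Let $G=\SL_n(\bbF_q)$, with coordinates indexed by $\bbZ_n$.
For $i\in\bbZ_n$, let $L_i$ be the copy of $\SL_2(\bbF_q)$ acting on coordinates $i$ and $i+1$.
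For $J\subsetneq\bbZ_n$, let $G_J$ be the subgroup generated by the $L_i$ with $i\in J$.
Put
\[
  \caK=\{K\subseteq\bbZ_n : |K|\leq 2\},\qquad S=\bigcup_{K\in\caK}G_K .
\]
Only the values of a function on $S$ will matter.
We write $\|X\|=(\tr X^*X)^{1/2}$ for the unnormalized Frobenius norm.
The \emph{defect} of $f:S\to U(d)$ is
\[
  \df(f)=\max_{K\in\caK}\ \max_{x,y\in G_K}\|f(x)f(y)-f(xy)\|,
\]
and $f$ is a \emph{local homomorphism} if its defect is zero.
For all $q\geq q_0(n)$, we show the following:
\begin{itemize}
\itemsep=0pt
\item Every $f:S\to U(d)$ of defect $\delta$ is within $O(\delta)$, at every point of $S$, of a local homomorphism of dimension at most $d+O(\delta^2)$ (Theorem~\ref{the:main}).
\item Being a local homomorphism is tolerantly testable with $O(1/\epsilon^2)$ matrix--vector queries, independently of $d$ and $q$ (Theorem~\ref{the:test}).
\end{itemize}
We do not assume that $\delta$ is small.
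The main case is $\delta^2=\epsilon^2 d$, in which each identity may fail completely on a subspace of dimension proportional to $d$.

\paragraph{Stability of infinite groups:}
Let $R=\bbF_q[t,t^{-1}]$.
Local homomorphisms are exactly the unitary representations of the Steinberg group $\St_n(R)$, a central extension of $\SL_n(R)$ by $\bbF_q^\times$.
For the same $n$ and $q$, we deduce:
\begin{itemize}
\itemsep=0pt
\item $\SL_n(R)$ and $\St_n(R)$ are flexibly stable with linear rate, both in the Hilbert--Schmidt norm and in permutations (Theorem~\ref{the:stable}).
\item $\St_n(R)$ is not hyperlinear, and therefore not sofic (Theorem~\ref{the:nonhyp}).
\end{itemize}
To our knowledge, no infinite residually finite group with property (T) was known to be flexibly stable in either sense.
The increase in dimension cannot be avoided~\cite{BL}.
The second item shows that a finite central extension of a linear group can fail to be hyperlinear.
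It also gives a short disproof of Connes' embedding conjecture, which was first refuted in~\cite{JNVWY}.
We claim no priority for the bare existence of non-sofic or non-hyperlinear groups.
Our contribution is the stability theorem and the example it yields.
We do not compute $q_0$, and the argument says nothing about $\SL_n(\bbZ)$.

\paragraph{Our approach:}
We halve the defect while moving $f$ by $O(\delta)$, and then iterate.
If we delete the index $0$, or the index $4$, from the cycle $\bbZ_n$, the remaining identities present the finite group $G$.
This gives two exact representations close to parts of $f$.
Now cut the cycle at $\pm j$, where $j\in\{1,2,3\}$.
What remains is a product $A\times B$ of two blocks, one containing $L_0$ and the other containing $L_4$.
The two representations define an equivariant operator $M$, whose singular vectors of large singular value span an exact representation of $A\times B$.

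The key point is that $MM^*$ is an average over $B$ of operators that are already exactly invariant under a large subgroup of $B$.
Averaging over $L_4$ alone gives the same result, up to an error that is a vanishing fraction of $\delta$ as $q\to\infty$.
Thus the three cuts give representations that agree much better than $f$ did, and every pair of indices survives one of the cuts.
The only nonlinear step is a spectral truncation.
It is harmless because only $O(\delta^2)$ eigenvalues are far from $0$ and $1$.

\paragraph{Related work:}
Stability was formulated as a testing problem in~\cite{BLM}, and its efficiency is studied in~\cite{CVY}.
See~\cite{FW} for recent work on its flexible versions.
The closest result to ours is due to De Chiffre, Glebsky, Lubotzky and Thom~\cite{DGLT}.
They used the vanishing of second cohomology to prove stability for certain higher rank lattices when the unnormalized defect $\delta$ tends to zero.
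Their linearization discards terms of order $\delta^2$, which is not possible when $\delta^2$ is proportional to $d$.
When an identity is counted only as true or false, the corresponding local-to-global theorems are those on cosystolic expansion~\cite{EK,DD}.
Chapman and Lubotzky~\cite{CL} asked for analogues with permutation coefficients.
Bowen and Burton~\cite{BB}, Dogon~\cite{Dogon}, and Gohla and Thom~\cite{GT} showed that flexible stability of various lattices would yield non-sofic or non-hyperlinear groups.

We borrow several ideas.
Iterated reduction of the defect comes from~\cite{Kazhdan,DGLT}, and the embedding into the regular representation is the standard proof of the theorem of~\cite{GH}.
Random spectral thresholds go back to Connes~\cite{Connes}.
Nearly orthogonal fixed spaces of finite subgroups are used in~\cite{DJ,EJ}.
Matching local solutions by sampling is familiar from agreement testing~\cite{BM,DD2}.
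The deduction of non-approximability from stability follows~\cite{DGLT}, and uses the phenomenon of non-residually finite central extensions found by Deligne~\cite{Deligne}.

\paragraph{Organization:}
Section~\ref{sec:pre} contains three preparatory lemmas.
We prove the correction theorem in Section~\ref{sec:correct} and analyze the tester in Section~\ref{sec:test}.
Section~\ref{sec:infinite} treats infinite groups.

\section{Preliminaries}\label{sec:pre}

Hilbert spaces are finite-dimensional unless stated otherwise, and $\|\cdot\|_{\op}$ is the operator norm.
We use $\|XY\|\leq\|X\|_{\op}\|Y\|$ and its mirror image without comment.
If $U$ is a unitary polar factor of a square matrix $X$, then
\begin{equation}\label{eq:polar}
  \|X-U\|\leq\|X^*X-I\|,
\end{equation}
because $|s-1|\leq|s^2-1|$ for $s\geq0$.

For a finite set $\Omega$, the space $L^2(\Omega;H)$ of $H$-valued functions carries the inner product $\E_{x}\langle F(x),F'(x)\rangle$.
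An operator $X$ between two such spaces has \emph{kernel} $k$ if $(XF)(x)=\E_y k(x,y)F(y)$.
In that case $\|X\|^2=\E_{x,y}\|k(x,y)\|^2$.

\subsection{Spectral truncation}

For $\theta\in[1/3,2/3]$, let $\chi_\theta$ be the indicator function of $(\theta,\infty)$.
Let $h_\theta(s)=1/s$ for $s>\theta$, and $h_\theta(s)=0$ otherwise.

\begin{lemma}\label{lem:spectral}
Let $X,Y$ be Hermitian operators on the same space, and let $\Delta=\|X-Y\|$.
\begin{enumerate}
\itemsep=0pt
\item[(a)] If $Y$ is a projection, then $\|\chi_\theta(X)-Y\|\leq3\Delta$, and $X$ has at most $16\Delta^2$ eigenvalues in $[1/4,3/4]$.
\item[(b)] If $X$ has at most $m$ eigenvalues in $[1/4,3/4]$ and $\theta$ is uniform in $[1/3,2/3]$, then
\[\E_\theta\|\chi_\theta(X)-\chi_\theta(Y)\|^2\leq3\sqrt m\,\Delta+36\Delta^2.\]
\item[(c)] $\|h_\theta(X)-h_\theta(Y)\|^2\leq81\Delta^2+9\|\chi_\theta(X)-\chi_\theta(Y)\|^2$.
\end{enumerate}
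\end{lemma}
\begin{proof}
Take orthonormal eigenbases $(u_i)$ of $X$ and $(v_j)$ of $Y$, with eigenvalues $s_i$ and $t_j$.
Put $w_{ij}=|\langle u_i,v_j\rangle|^2$, so that $\sum_jw_{ij}=1$.
For any functions $\varphi$ and $\psi$,
\[
  \|\varphi(X)-\psi(Y)\|^2=\sum_{i,j}w_{ij}\,|\varphi(s_i)-\psi(t_j)|^2 .
\]
For (a), note that if $t\in\{0,1\}$, then $|\chi_\theta(s)-t|\leq3|s-t|$ for all $s$, and $|s-t|\geq1/4$ for $s\in[1/4,3/4]$.

For (b), the threshold separates $s_i$ from $t_j$ with probability at most $3|s_i-t_j|$.
By Cauchy--Schwarz, the terms with $s_i\in[1/4,3/4]$ contribute at most $3\sqrt m\,\Delta$.
In the other terms, separation forces $|s_i-t_j|\geq1/12$, so its probability is at most $36|s_i-t_j|^2$.

For (c), we have $|h_\theta(s)-h_\theta(t)|\leq9|s-t|$ if $\theta$ does not separate $s$ from $t$, and $|h_\theta(s)-h_\theta(t)|\leq3$ if it does.
\end{proof}

\subsection{Block subgroups}

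For $J\subsetneq\bbZ_n$, the group $G_J$ is block diagonal.
It is a direct product with one factor $\SL_{k+1}(\bbF_q)$ for each maximal run of $k$ cyclically consecutive indices in $J$.

If $J\cup J'\neq\bbZ_n$, then $G_J\cap G_{J'}=G_{J\cap J'}$.
To see this, rotate the coordinates so that $J,J'\subseteq\{1,\ldots,n-1\}$.
Then $G_J$ consists of the matrices in $G$ that, for each $i\in\{1,\ldots,n-1\}\setminus J$, split into diagonal blocks of sizes $i$ and $n-i$, both of determinant one.
In particular, every $x\in S$ has a smallest set $K(x)\in\caK$ with $x\in G_{K(x)}$.

The same definitions make sense over any field.
Let $S_J$ be the union of the $G_K$ with $K\in\caK$ and $K\subseteq J$.
We use the following form of the Curtis--Tits theorem.

\begin{proposition}[\cite{Tits,Allcock1,Steinberg}]\label{pro:CT}
Over any field, and for any $J\subsetneq\bbZ_n$, the group $G_J$ is presented by the generators $S_J$ and the multiplication tables of the groups $G_K$ with $K\in\caK$ and $K\subseteq J$.
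\end{proposition}

This form combines two statements.
By~\cite{Allcock1}, a Steinberg group of spherical type is the direct limit of the groups attached to one or two nodes of its diagram.
By~\cite{Steinberg}, the further relations that define $\SL_m$ over a field involve one node each.

When a number $\delta\geq0$ is understood, we write
\[X\approx Y\quad\text{for}\quad\|X-Y\|=O(\delta).\]

\begin{lemma}\label{lem:extend}
Let $f:S\to U(H)$ have defect at most $\delta$.
There are functions $f_J:G_J\to U(H)$, one for each $J\subsetneq\bbZ_n$, such that
\begin{enumerate}
\itemsep=0pt
\item[(a)] $f_J(x)f_J(y)\approx f_J(xy)$ for all $x,y\in G_J$;
\item[(b)] $f_J(x)\approx f_{J'}(x)$ whenever $J\subseteq J'$ and $x\in G_J$;
\item[(c)] $f_K(x)\approx f(x)$ whenever $K\in\caK$ and $x\in G_K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Gaussian elimination, there is $\ell=\ell(n)\geq1$ such that, over any field, every element of $G_J$ is a product of at most $\ell$ elements of $S_J$.
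A \emph{move} on a word over $S_J$ replaces two adjacent letters from a common $G_K$, $K\subseteq J$, by their product, or deletes a letter $1$, or reverses one of these operations.
By Proposition~\ref{pro:CT}, two words with the same product are connected by finitely many moves.

We claim that for words of length at most $2\ell$, the number of moves is bounded independently of the field.
Suppose not.
Then, for some $J$ and some pair of lengths, there is for each $m$ a field and a pair of words over it that have the same product but are not connected by $m$ moves.
For fixed $m$, both conditions are first-order statements about the matrix entries.
By \L o\'s's theorem, a nonprincipal ultraproduct of these examples is a pair of words over a field that have the same product and are not connected by any number of moves.
This contradicts Proposition~\ref{pro:CT}.

For $x\in G_J$, fix a word $s_1\cdots s_k$ for $x$ over $S_J$ with $k\leq\ell$, and put $f_J(x)=f(s_1)\cdots f(s_k)$.
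Since $\|f(1)-I\|\leq\delta$, a move changes such a product by at most $\delta$.
Each of (a), (b) and (c) compares two words of length at most $2\ell$ with the same product.
\end{proof}

Part (a) also gives $f_J(1)\approx I$ and $f_J(x^{-1})\approx f_J(x)^*$.

\subsection{Averaging over a small subgroup}

In a unitary representation, $\Pi_L$ denotes the average of the operators of a subgroup $L$.
It is the orthogonal projection onto the $L$-fixed vectors.

\begin{lemma}\label{lem:angle}
There is $\eta=\eta(q)\leq1$, with $\eta=O(q^{-1/2}\log q)$, for which the following holds.
Let $B=\SL_k(\bbF_q)$ with $k\leq n$, let $2\leq s\leq k-2$, and let $B^\circ=\SL_s(\bbF_q)\times\SL_{k-s}(\bbF_q)$ be the block diagonal subgroup.
Let $B'\leq B$ contain the copy of $\SL_2(\bbF_q)$ on coordinates $s,s+1$.
Then every $B^\circ$-fixed vector $v$ in a unitary representation of $B$ satisfies
\[
  \|\Pi_{B'}v-\Pi_Bv\|\leq\eta\,\|v-\Pi_Bv\| .
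\]
\end{lemma}
\begin{proof}
Passing to the orthogonal complement of the $B$-fixed vectors, we may assume that $\Pi_B=0$ and $\|v\|=1$.
Let $U^+$ and $U^-$ be the upper and lower block unitriangular groups for the blocks $(s,k-s)$.
They are abelian and are normalized by $B^\circ$.
Let $X^\pm\leq U^\pm\cap B'$ be the groups of elementary matrices at positions $(s,s+1)$ and $(s+1,s)$, respectively.

Let $w$ be $B^\circ$-fixed.
The characters of $U^+$ are indexed by $s\times(k-s)$ matrices $\xi$ over $\bbF_q$, and we decompose $w=\sum_\xi w_\xi$ accordingly.
The norm $\|w_\xi\|$ is constant on $B^\circ$-orbits.
A character is trivial on $X^+$ exactly when one specified entry of $\xi$ vanishes.
For a random point in the orbit of $\xi\neq0$, that entry is distributed as $a^T\xi b$, where $a$ and $b$ are independent uniform nonzero vectors.
It therefore vanishes with probability at most $2/q$.
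Hence $\|\Pi_{X^+}w-\Pi_{U^+}w\|^2\leq(2/q)\|w\|^2$, and the same holds for $X^-$ and $U^-$.
Since $\Pi_{B'}=\Pi_{B'}\Pi_{X^\pm}$, we get
\[
  \|\Pi_{B'}w-\Pi_{B'}\Pi_{U^\pm}w\|\leq\sqrt{2/q}\,\|w\| .
\]
The vector $\Pi_{U^\pm}w$ is again $B^\circ$-fixed, so we can iterate.
With $\kappa=\|\Pi_{U^-}\Pi_{U^+}\|_{\op}$, we obtain, for every $m\geq1$,
\begin{equation}\label{eq:iterate}
  \|\Pi_{B'}v\|\leq2m\sqrt{2/q}+\kappa^m .
\end{equation}

Every elementary matrix lies in $U^+\cup U^-$ or is a commutator of two elements of this set.
Thus every element of $B$ is a product of at most $m_0=O(1)$ elements of $U^+\cup U^-$.
If $\kappa>0$, take a $U^+$-fixed unit vector $w$ with $\|\Pi_{U^-}w\|=\kappa$.
Each element of $U^+\cup U^-$ moves $w$ by at most $2\sqrt{1-\kappa^2}$.
Therefore $1=\|w-\Pi_Bw\|\leq2m_0\sqrt{1-\kappa^2}$, and $\kappa$ is bounded away from $1$ independently of $q$.
Now take $m=O(\log q)$ in~\eqref{eq:iterate}.
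\end{proof}

\section{Correcting Approximate Local Homomorphisms}\label{sec:correct}

In this section we prove the main theorem.
We write $X\oplus0$ for a matrix $X$ padded with zeros.

\begin{theorem}\label{the:main}
For every $n\geq8$ there are $q_0$ and $C$ such that the following holds for all prime powers $q\geq q_0$ and all $d\geq1$.
If $f:S\to U(d)$ has defect $\delta$, then there are $d'$ with $d\leq d'\leq d+C\delta^2$ and a local homomorphism $g:S\to U(d')$ such that
\[
  \max_{x\in S}\|f(x)\oplus0-g(x)\|\leq C\delta .
\]
\end{theorem}

The theorem follows by iterating the next lemma, in which $\eta$ is the number from Lemma~\ref{lem:angle}.
Operators on a subspace are extended by zero on its orthogonal complement.

\begin{lemma}\label{lem:step}
Let $f:S\to U(H)$ have defect $\delta$.
There are an isometry $W:H\to\caH$, a subspace $H'\subseteq\caH$ with orthogonal projection $E'$, and a function $f':S\to U(H')$ such that
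\[
  \df(f')=O(\sqrt\eta\,\delta),\qquad E'\approx WW^*,\qquad f'(x)\approx Wf(x)W^*\quad\text{for all }x\in S.
\]
\end{lemma}

We prove the lemma in Sections~\ref{sub:boxes}--\ref{sub:new}.
Fix $f$ and the functions $f_J$ of Lemma~\ref{lem:extend}.
Besides $\approx$, we use the finer relation
\[
  X\doteq Y\quad\text{for}\quad\|X-Y\|=O(\sqrt\eta\,\delta).
\]
Both relations are preserved by adjoints, by averages, and by multiplication by operators of operator norm $O(1)$.

\subsection{Exact representations of the product subgroups}\label{sub:boxes}

Let $P=\bbZ_n\setminus\{0\}$ and $Q=\bbZ_n\setminus\{4\}$.
The groups $G_P$ and $G_Q$ both equal $G$, but the functions $f_P$ and $f_Q$ may be far apart.
Let $\rho$ be the representation of $G$ on $H_0=L^2(G;H)$ given by $(\rho(g)F)(x)=F(xg)$.
Define isometries $V_P,V_Q:H\to H_0$ by $(V_P\xi)(x)=f_P(x)\xi$ and $(V_Q\xi)(x)=f_Q(x)\xi$.
By Lemma~\ref{lem:extend}, for $g\in G_J$ we have
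\begin{equation}\label{eq:intertwine}
  \rho(g)V_P\approx V_Pf_J(g)\ \text{ if }J\subseteq P,\qquad
  \rho(g)V_Q\approx V_Qf_J(g)\ \text{ if }J\subseteq Q .
\end{equation}
Put
\[
  T=\E_{g\in G_{P\cap Q}}\rho(g)V_PV_Q^*\rho(g)^{-1}.
\]
Then $\|T\|_{\op}\leq1$, both $T$ and $T^*$ commute exactly with $\rho(G_{P\cap Q})$, and $T\approx V_PV_Q^*$ by~\eqref{eq:intertwine}.

The letters $\alpha,\beta,\gamma$ will denote nonempty subsets of $\{1,2,3\}$.
Put
\[
  J_\alpha=\bbZ_n\setminus\{\pm j:j\in\alpha\},\qquad\Lambda_\alpha=G_{J_\alpha},\qquad f_\alpha=f_{J_\alpha}.
\]
The indices $0$ and $4$ lie in different runs of $J_\alpha$.
Hence
\[
  \Lambda_\alpha=A_\alpha\times B_\alpha\times D_\alpha,
\]
where $A_\alpha$ is the block containing $L_0$, $B_\alpha$ is the block containing $L_4$, and $D_\alpha$ is the product of the other blocks.
The group $A_\alpha$ depends only on $\min\alpha$, and $B_\alpha$ depends only on $\max\alpha$.
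Let $A_\alpha^\circ$ and $B_\alpha^\circ$ be the subgroups obtained by removing the index $0$ and the index $4$ from the respective runs.
The groups $A_\alpha^\circ$, $B_\alpha^\circ$ and $D_\alpha$ lie in $G_{P\cap Q}$.
Put
\[
  \Lambda_\alpha^P=G_{J_\alpha\cap P}=A_\alpha^\circ\times B_\alpha\times D_\alpha,\qquad
  \Lambda_\alpha^Q=G_{J_\alpha\cap Q}=A_\alpha\times B_\alpha^\circ\times D_\alpha .
\]

Let $\caH_\alpha=L^2(\Lambda_\alpha;H_0)$, with the left translation action $(\tau_\alpha(g)F)(g')=F(g^{-1}g')$.
Define
\[
  \caP_\alpha=\{F\in\caH_\alpha:F(gp)=\rho(p)^{-1}F(g)\text{ for all }g\in\Lambda_\alpha,\ p\in\Lambda_\alpha^P\}.
\]
The orthogonal projection onto $\caP_\alpha$ is $(\Pi_\alpha^PF)(g)=\E_{p\in\Lambda_\alpha^P}\rho(p)F(gp)$.
Define $\caQ_\alpha$ and $\Pi_\alpha^Q$ in the same way from $\Lambda_\alpha^Q$.
Letting $T$ act pointwise, put
\[
  M_\alpha=\Pi_\alpha^P\,T\,\Pi_\alpha^Q .
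\]
This is a contraction on $\caH_\alpha$ that commutes with $\tau_\alpha$.
If $F\in\caQ_\alpha$, then $\rho(p)TF(gp)$ is unchanged when $p$ is multiplied on the right by an element of $A_\alpha^\circ\times D_\alpha$.
This observation and its mirror image give
\begin{equation}\label{eq:M}
\begin{aligned}
  (M_\alpha F)(g)&=\E_{y\in B_\alpha}\rho(y)TF(gy)&&\text{for }F\in\caQ_\alpha,\\
  (M_\alpha^*F)(g)&=\E_{x\in A_\alpha}\rho(x)T^*F(gx)&&\text{for }F\in\caP_\alpha .
\end{aligned}
\end{equation}
Finally, define an isometry $W_\alpha:H\to\caH_\alpha$ by $(W_\alpha\xi)(g)=V_Pf_\alpha(g)^*\xi$.
By Lemma~\ref{lem:extend}(a),
\begin{equation}\label{eq:W}
  \tau_\alpha(g)W_\alpha\approx W_\alpha f_\alpha(g)\qquad\text{for }g\in\Lambda_\alpha.
\end{equation}

\begin{lemma}\label{lem:near-projection}
We have $M_\alpha M_\alpha^*\approx W_\alpha W_\alpha^*$.
Moreover, $\|(M_\alpha F)(g)\|\leq\|F\|$ for all $F\in\caH_\alpha$ and $g\in\Lambda_\alpha$.
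\end{lemma}
\begin{proof}
We have $(M_\alpha F)(g)=\E_{p,k}\rho(p)T\rho(k)F(gpk)$, where $p\in\Lambda_\alpha^P$ and $k\in\Lambda_\alpha^Q$ are uniform.
Since $\Lambda_\alpha=\Lambda_\alpha^P\Lambda_\alpha^Q$, the product $pk$ is uniform in $\Lambda_\alpha$.
So the kernel of $M_\alpha$ at $(g,g')$ is the average of $\rho(p)T\rho(k)$ over the pairs with $pk=g^{-1}g'$.
This average is a contraction, which gives the second claim.

By~\eqref{eq:intertwine}, each term of the average satisfies
\[
  \rho(p)T\rho(k)\approx V_Pf_\alpha(p)f_\alpha(k)V_Q^*\approx V_Pf_\alpha(g)^*f_\alpha(g')V_Q^* .
\]
The right side is the kernel of $W_\alpha\widetilde W_\alpha^*$, where $\widetilde W_\alpha$ is the isometry defined like $W_\alpha$ with $V_Q$ in place of $V_P$.
Thus $M_\alpha\approx W_\alpha\widetilde W_\alpha^*$, and the first claim follows.
\end{proof}

For a threshold $\theta\in[1/3,2/3]$, to be chosen below, put
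\begin{equation}\label{eq:E}
  E_\alpha=\chi_\theta(M_\alpha M_\alpha^*)=M_\alpha\,h_\theta(M_\alpha^*M_\alpha)\,M_\alpha^* .
\end{equation}
This projection commutes with $\tau_\alpha$, so its range is an exact representation of $\Lambda_\alpha$.
By Lemmas~\ref{lem:spectral}(a) and~\ref{lem:near-projection}, we have $E_\alpha\approx W_\alpha W_\alpha^*$ for every $\theta$.
The same lemmas show that $M_\alpha M_\alpha^*$, and hence $M_\alpha^*M_\alpha$, has $O(\delta^2)$ eigenvalues in $[1/4,3/4]$.

\subsection{Comparing different cuts}\label{sub:compare}

If $\alpha\subseteq\beta$, then $\Lambda_\beta\leq\Lambda_\alpha$.
Let $r:\caH_\alpha\to\caH_\beta$ be restriction of functions; we use the same letter for all such pairs.
It commutes with left translation by $\Lambda_\beta$, and it maps $\caP_\alpha$ into $\caP_\beta$ and $\caQ_\alpha$ into $\caQ_\beta$.

The operator norm of $r$ is not $O(1)$, and we use the following substitute.
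Suppose that an operator $X$ with values in $\caH_\alpha$ intertwines some unitary representation of $\Lambda_\alpha$ with $\tau_\alpha$.
Then the Frobenius norm of the map $v\mapsto(Xv)(g)$ does not depend on $g$.
Therefore
\begin{equation}\label{eq:restrict}
  \|rX\|=\|X\| .
\end{equation}

The gain in the whole argument comes from the next lemma.

\begin{lemma}\label{lem:gram}
Let $\alpha\subseteq\beta$.
\begin{enumerate}
\itemsep=0pt
\item[(a)] If $\min\alpha=\min\beta$, then $r$ maps $\caP_\alpha$ unitarily onto $\caP_\beta$.
Identifying these spaces, we have $\|M_\alpha M_\alpha^*-M_\beta M_\beta^*\|=O(\eta\delta)$.
\item[(b)] If $\max\alpha=\max\beta$, then $r$ maps $\caQ_\alpha$ unitarily onto $\caQ_\beta$.
Identifying these spaces, we have $\|M_\alpha^*M_\alpha-M_\beta^*M_\beta\|=O(\eta\delta)$, and $rM_\alpha=M_\beta$ on $\caQ_\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
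For (a), write $A=A_\alpha=A_\beta$.
Restriction to $A$ identifies each of $\caP_\alpha$ and $\caP_\beta$ unitarily with the space of all $F\in L^2(A;H_0)$ such that $F(xx_0)=\rho(x_0)^{-1}F(x)$ for $x_0\in A^\circ$.

For $x\in A$, put $Y(x)=T\rho(x)T^*$.
Let $B_\alpha$ act on the operators on $H_0$ by conjugation through $\rho$.
This action is unitary for the Frobenius norm, and we write $\Pi_{B_\alpha}$ and $\Pi_{B_\beta}$ for the corresponding averages.
For $F\in\caP_\alpha$, $x\in A$ and $y\in B_\alpha$, we have $F(gyx)=F(gxy)=\rho(y)^{-1}F(gx)$.
Hence~\eqref{eq:M} gives
\[
  (M_\alpha M_\alpha^*F)(g)=\E_{x\in A}\bigl(\Pi_{B_\alpha}Y(x)\bigr)F(gx),
\]
and the same formula holds for $\beta$.
It therefore suffices to prove that, for every $x\in A$,
\begin{equation}\label{eq:gain}
  \|\Pi_{B_\beta}Y(x)-\Pi_{B_\alpha}Y(x)\|=O(\eta\delta).
\end{equation}

We may assume $B_\beta\neq B_\alpha$.
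Then the run of $B_\alpha$ contains $3$, $4$ and $5$, so Lemma~\ref{lem:angle} applies with $B=B_\alpha$, $B^\circ=B_\alpha^\circ$ and $B'=B_\beta\geq L_4$.
The operator $Y(x)$ is exactly $B_\alpha^\circ$-fixed, since $\rho(B_\alpha^\circ)$ commutes with $T$, $T^*$ and $\rho(x)$.
It is also nearly $B_\alpha$-fixed.
Indeed, $A\leq\Lambda_\alpha^Q$ and $B_\alpha\leq\Lambda_\alpha^P$, so~\eqref{eq:intertwine} gives $Y(x)\approx V_Pf_\alpha(x)V_P^*$ and, for $y\in B_\alpha$,
\[
  \rho(y)Y(x)\rho(y)^{-1}\approx V_Pf_\alpha(y)f_\alpha(x)f_\alpha(y)^*V_P^*\approx V_Pf_\alpha(x)V_P^*\approx Y(x).
\]
The middle step uses that $x$ and $y$ commute in $\Lambda_\alpha$.
Thus $\|Y(x)-\Pi_{B_\alpha}Y(x)\|=O(\delta)$, and Lemma~\ref{lem:angle} gives~\eqref{eq:gain}.

For (b), exchange $(P,A,T)$ with $(Q,B,T^*)$ in this argument.
If $A_\beta\neq A_\alpha$, then the run of $A_\alpha$ contains $-1$, $0$ and $1$, so Lemma~\ref{lem:angle} applies again.
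The identity $rM_\alpha=M_\beta$ follows from~\eqref{eq:M}, because $B_\alpha=B_\beta$.
\end{proof}

For $\alpha\subseteq\beta$, define $R_{\beta\alpha}=rE_\alpha:\caH_\alpha\to\caH_\beta$.
It satisfies
\[
  R_{\beta\alpha}E_\alpha=R_{\beta\alpha},\qquad R_{\beta\alpha}\tau_\alpha(g)=\tau_\beta(g)R_{\beta\alpha}\quad\text{for }g\in\Lambda_\beta .
\]
Lemma~\ref{lem:near-projection} gives $\|rM_\alpha\|_{\op}\leq1$, and $\|h_\theta(M_\alpha^*M_\alpha)M_\alpha^*\|_{\op}\leq\sqrt3$.
Hence $\|R_{\beta\alpha}\|_{\op}\leq\sqrt3$ by~\eqref{eq:E}.

\begin{lemma}\label{lem:unitary}
There is $\theta\in[1/3,2/3]$ such that, for all $\alpha\subseteq\beta\subseteq\gamma$,
\begin{gather}
  R_{\beta\alpha}^*R_{\beta\alpha}\doteq E_\alpha,\qquad R_{\beta\alpha}R_{\beta\alpha}^*\doteq E_\beta,\label{eq:unitary}\\
  E_\beta R_{\beta\alpha}\doteq R_{\beta\alpha},\qquad R_{\gamma\beta}R_{\beta\alpha}\doteq R_{\gamma\alpha}.\label{eq:compose}
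\end{gather}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:gram} provides $O(1)$ pairs of Hermitian operators $(X,X')$ with $\|X-X'\|=O(\eta\delta)$.
In each pair, $X$ has $O(\delta^2)$ eigenvalues in $[1/4,3/4]$.
By Lemma~\ref{lem:spectral}(b),
\[
  \E_\theta\|\chi_\theta(X)-\chi_\theta(X')\|^2=O(\delta\cdot\eta\delta+\eta^2\delta^2)=O(\eta\delta^2).
\]
Summing over the pairs, we can fix one $\theta$ with $\chi_\theta(X)\doteq\chi_\theta(X')$ for all of them.
By Lemma~\ref{lem:spectral}(c), we also have $h(X)\doteq h(X')$, where $h=h_\theta$.
Below we abbreviate $R_{\beta\alpha}$ to $R$.

If $\min\alpha=\min\beta$, then $r$ is unitary on $\caP_\alpha$, which contains the range of $E_\alpha$.
So~\eqref{eq:unitary} follows from $\chi_\theta(X)\doteq\chi_\theta(X')$.

If $\max\alpha=\max\beta$, let $X=M_\alpha^*M_\alpha$ and $X'=M_\beta^*M_\beta$, acting on $\caQ_\alpha=\caQ_\beta$.
Then $R=M_\beta h(X)M_\alpha^*$.
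Since $h(X)Xh(X)=h(X)$, we get
\begin{align*}
  R^*R&=M_\alpha h(X)X'h(X)M_\alpha^*\doteq M_\alpha h(X)M_\alpha^*=E_\alpha,\\
  RR^*&=M_\beta h(X)M_\beta^*\doteq M_\beta h(X')M_\beta^*=E_\beta .
\end{align*}
So~\eqref{eq:unitary} holds in this case too.

Next we show that~\eqref{eq:unitary} for a pair $(\alpha,\beta)$ implies~\eqref{eq:compose} for that pair and every $\gamma\supseteq\beta$.
We have
\[
  (I-E_\beta)R=(I-E_\beta)RE_\alpha\doteq(I-E_\beta)RR^*R\doteq(I-E_\beta)E_\beta R=0 .
\]
The operator $(I-E_\beta)R$ is $\Lambda_\beta$-equivariant.
Hence $R_{\gamma\alpha}-R_{\gamma\beta}R=r(I-E_\beta)R\doteq0$ by~\eqref{eq:restrict}.

Finally, let $\alpha\subseteq\beta$ be arbitrary, and put $\alpha'=\alpha\cup\{\min\beta\}$.
Then $\max\alpha=\max\alpha'$ and $\min\alpha'=\min\beta$.
By the cases already proved, $R\doteq R_2R_1$, where $R_1=R_{\alpha'\alpha}$ and $R_2=R_{\beta\alpha'}$.
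Therefore
\[
  R^*R\doteq R_1^*E_{\alpha'}R_1\doteq R_1^*R_1\doteq E_\alpha,\qquad
  RR^*\doteq R_2E_{\alpha'}R_2^*=R_2R_2^*\doteq E_\beta .
\]
This proves~\eqref{eq:unitary} for all pairs, and~\eqref{eq:compose} follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}\label{sub:new}

Let $\omega=\{1,2,3\}$.
Put $\caH=\caH_\omega$, $W=W_\omega$ and $E'=E_\omega$, and let $H'$ be the range of $E'$.
We already know that $E'\approx WW^*$.
For $g\in\Lambda_\alpha$, define an operator on $\caH$ by
\[
  \varphi_\alpha(g)=R_{\omega\alpha}\,\tau_\alpha(g)\,R_{\omega\alpha}^* .
\]
Clearly $\varphi_\alpha(g)^*=\varphi_\alpha(g^{-1})$.
Since $E_\alpha$ commutes with $\tau_\alpha$, Lemma~\ref{lem:unitary} gives
\begin{equation}\label{eq:mult}
  \varphi_\alpha(g)\varphi_\alpha(g')\doteq\varphi_\alpha(gg'),\qquad
  \varphi_\alpha(1)\doteq E',\qquad
  E'\varphi_\alpha(g)E'\doteq\varphi_\alpha(g).
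\end{equation}
If $\alpha\subseteq\beta$ and $g\in\Lambda_\beta$, the same lemma gives
\begin{equation}\label{eq:agree}
  \varphi_\alpha(g)\doteq R_{\omega\beta}R_{\beta\alpha}\tau_\alpha(g)R_{\beta\alpha}^*R_{\omega\beta}^*
  =R_{\omega\beta}\tau_\beta(g)R_{\beta\alpha}R_{\beta\alpha}^*R_{\omega\beta}^*
  \doteq\varphi_\beta(g).
\end{equation}

We next compare $\varphi_\alpha$ with $f_\alpha$.
Let $N_\alpha$ be the operator on $\caH_\alpha$ with kernel $V_Pf_\alpha(g^{-1}g')V_P^*$.
It commutes with $\tau_\alpha$.
At every pair $(g,g')$, its kernel is within $O(\delta)$ of $V_Pf_\alpha(g)^*f_\alpha(g')V_P^*$, which is the kernel of $W_\alpha W_\alpha^*$.
Consequently $N_\alpha\approx W_\alpha W_\alpha^*\approx E_\alpha$, and also $rN_\alpha\approx rW_\alpha W_\alpha^*$.
We have $rE_\alpha\approx rN_\alpha$ by~\eqref{eq:restrict}, and $rW_\alpha\approx W$ by Lemma~\ref{lem:extend}(b).
Together these give $R_{\omega\alpha}\approx WW_\alpha^*$.
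By~\eqref{eq:W},
\begin{equation}\label{eq:close}
  \varphi_\alpha(g)\approx WW_\alpha^*\tau_\alpha(g)W_\alpha W^*\approx Wf_\alpha(g)W^* .
\end{equation}

For $K\in\caK$, let $\alpha(K)$ be the set of $j\in\{1,2,3\}$ such that neither $j$ nor $-j$ lies in $K$.
The three pairs $\{\pm j\}$ are disjoint and $|K|\leq2$, so $\alpha(K)$ is nonempty.
Also $G_K\leq\Lambda_{\alpha(K)}$.
For $x\in S$, let $f'(x)\in U(H')$ be a unitary polar factor of $E'\varphi_{\alpha(K(x))}(x)E'$.
By~\eqref{eq:polar} and~\eqref{eq:mult}, we have $f'(x)\doteq\varphi_{\alpha(K(x))}(x)$.

If $x\in G_K$, then $K(x)\subseteq K$, and so $\alpha(K)\subseteq\alpha(K(x))$.
Hence~\eqref{eq:agree} shows that
\[
  f'(x)\doteq\varphi_{\alpha(K)}(x)\qquad\text{for all }K\in\caK\text{ and }x\in G_K .
\]
Now~\eqref{eq:mult} gives $\df(f')=O(\sqrt\eta\,\delta)$.
Finally,~\eqref{eq:close} and Lemma~\ref{lem:extend}(b,c) give $f'(x)\approx Wf(x)W^*$.
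\qed

\subsection{Proof of Theorem~\ref{the:main}}

The constants in Lemma~\ref{lem:step} do not depend on $q$, and $\eta(q)\to0$.
Choose $q_0$ so that the lemma gives $\df(f')\leq\df(f)/2$ for all $q\geq q_0$.

Regard $\bbC^d$ as a subspace of $\ell^2$, with projection $E^{(0)}$, and put $f^{(0)}=f$.
In each application of the lemma, we can embed $\caH$ in $\ell^2$ so that $W$ becomes the inclusion.
We obtain finite rank projections $E^{(k)}$ and unitary-valued functions $f^{(k)}$ on their ranges, with $\df(f^{(k)})\leq2^{-k}\delta$ and
\[
  \|E^{(k+1)}-E^{(k)}\|+\max_{x\in S}\|f^{(k+1)}(x)-f^{(k)}(x)\|=O(2^{-k}\delta).
\]
These sequences converge in the Frobenius norm, to limits $E$ and $g(x)$ with $E\approx E^{(0)}$ and $g(x)\approx f(x)$.
The limit $E$ is a projection of finite Frobenius norm, so it has finite rank.
The function $g$ is a local homomorphism into the unitary group of its range.

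We have $|\tr E-d|\leq\|E-E^{(0)}\|^2=O(\delta^2)$.
If $\tr E<d$, add $d-\tr E$ orthogonal directions on which $g$ acts trivially.
This changes $E$ and $g(x)$ by $O(\delta)$.
Now $d'=\tr E$ satisfies $d\leq d'\leq d+O(\delta^2)$.

Let $c_1,\ldots,c_d\in[0,1]$ be the singular values of $E$ restricted to $\bbC^d$.
Let $U$ be an isometry from $\bbC^d$ into the range of $E$ given by the polar decomposition of this restriction.
Then
\[
  \|U-E^{(0)}\|^2=2\sum_i(1-c_i)\leq2\sum_i(1-c_i^2)\leq\|E-E^{(0)}\|^2 .
\]
Hence $g(x)\approx Uf(x)U^*$.
It remains to write $g$ in an orthonormal basis that begins with the image under $U$ of the standard basis of $\bbC^d$.
\qed

\section{Testing Local Homomorphisms}\label{sec:test}

Let $\mu$ be the distribution on $S$ obtained by choosing a uniform nonempty $K\in\caK$ and then a uniform element of $G_K$.
For $f:S\to U(d)$, define
\[
  \dist(f)=\inf_g\ \frac12\Bigl(\frac1d\E_{x\sim\mu}\|f(x)\oplus0-g(x)\|^2\Bigr)^{1/2},
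\]
where $g$ ranges over local homomorphisms of all dimensions $d'\geq d$.
This distance charges for the extra dimensions, since $\|f(x)\oplus0-g(x)\|^2\geq d'-d$.
A query specifies $x\in S$ and $\xi\in\bbC^d$, and returns $f(x)\xi$.

\begin{theorem}\label{the:test}
Let $n\geq8$ and $q\geq q_0(n)$.
One round of Algorithm~\ref{alg:test} rejects $f:S\to U(d)$ with probability $\Theta(\dist(f)^2)$.
Consequently, with $O(1/\epsilon^2)$ queries, the algorithm always accepts local homomorphisms, and rejects with probability at least $2/3$ if $\dist(f)\geq\epsilon$.
It accepts with probability at least $2/3$ if $\dist(f)\leq c\epsilon$, for a constant $c=c(n)>0$.
\end{theorem}

\begin{algorithm}[t!]
\caption{(Tester for local homomorphisms)}\label{alg:test}
\begin{algorithmic}[1]
\FOR{$\Theta(1/\epsilon^2)$ rounds}
\STATE Choose a uniform pair $(K',K)$ with $\emptyset\neq K'\subseteq K\in\caK$.
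\STATE Choose uniform $x\in G_K$ and $y\in G_{K'}$, and a uniform standard basis vector $\xi\in\bbC^d$.
\STATE Reject with probability $\|f(x)f(y)\xi-f(xy)\xi\|^2/4$.
\ENDFOR
\STATE Accept.
\end{algorithmic}
\end{algorithm}

Let $\delta^2=\E\|f(x)f(y)-f(xy)\|^2$, with $(x,y)$ drawn as in the algorithm.
One round rejects with probability $\delta^2/4d$.
We first pass from this average error to a uniform one.

\begin{lemma}\label{lem:average}
There is $\widetilde f:S\to U(d)$ with $\df(\widetilde f)=O(\delta)$ and $\E_{x\sim\mu}\|f(x)-\widetilde f(x)\|^2=O(\delta^2)$.
\end{lemma}
\begin{proof}
Fix a nonempty $K\in\caK$.
Let $\rho$ be the right regular representation on $L^2(G_K;\bbC^d)$, let $(V\xi)(x)=f(x)\xi$, and put $\psi_K(y)=V^*\rho(y)V$.
The quantity $e(y)=\|\rho(y)V-Vf(y)\|$ satisfies
\[e(y)^2=\E_{x\in G_K}\|f(xy)-f(x)f(y)\|^2.\]
So $e$ has mean square $O(\delta^2)$ on $G_{K'}$ for every nonempty $K'\subseteq K$.
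The same is true of $\|\psi_K(y)-f(y)\|$, which is at most $e(y)$.

Put $b(y)=\|(I-VV^*)\rho(y)V\|$.
Then $b(y)\leq e(y)$ and $b(y_1y_2)\leq b(y_1)+b(y_2)$.
Any $y\in G_K$ is a product $y_1y_2$ of two dependent elements, each uniform in $G_K$.
Hence $b(y)=O(\delta)$ for every $y$, and
\[
  \|\psi_K(x)\psi_K(y)-\psi_K(xy)\|\leq b(y)=O(\delta)\qquad\text{for all }x,y\in G_K .
\]
In particular, $\psi_K(y)^*\psi_K(y)=\psi_K(y^{-1})\psi_K(y)\approx I$.

For nonempty $K'\subseteq K$, the functions $\psi_K$ and $\psi_{K'}$ are within $O(\delta)$ of each other on average over $G_{K'}$, since both are that close to $f$.
Writing $y=y_1y_2$ as above, now inside $G_{K'}$, shows that $\psi_K(y)\approx\psi_{K'}(y)$ for every $y\in G_{K'}$.

Let $\widetilde f(1)=I$, and for $x\neq1$ let $\widetilde f(x)$ be a unitary polar factor of $\psi_{K(x)}(x)$.
By~\eqref{eq:polar}, we have $\widetilde f(x)\approx\psi_K(x)$ for every nonempty $K\in\caK$ and $x\in G_K$.
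Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:test}]
Applying Theorem~\ref{the:main} to $\widetilde f$ gives $\dist(f)^2=O(\delta^2/d)$.
Conversely, let $g$ be any local homomorphism of dimension at least $d$.
Then $\|f(x)f(y)-f(xy)\|$ is at most the sum of $\|f(z)\oplus0-g(z)\|$ over $z=x,y,xy$.
The distribution of each of these three points is at most a constant times $\mu$.
Hence $\delta^2/d=O(\dist(f)^2)$.
Each round makes three queries, and the remaining claims follow by repetition.
\end{proof}

\section{Stability of Infinite Groups}\label{sec:infinite}

In this section, $n\geq8$ and $q\geq\max(q_0(n),3)$ are fixed, and constants may depend on both.
Let $R=\bbF_q[t,t^{-1}]$.
The Steinberg group $\St_n(R)$ has generators $x_{ij}(a)$, for $i\neq j$ and $a\in R$.
Its relations are $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$, together with $[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)$ for $i\neq k$, and $[x_{ij}(a),x_{kl}(b)]=1$ for $j\neq k$ and $i\neq l$.

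Let $\Gamma$ be a group given by a finite presentation with generating set $\Sigma$.
It is \emph{flexibly Hilbert--Schmidt stable with linear rate} if the following holds.
Whenever $u:\Sigma\to U(d)$ satisfies $\|w(u)-I\|\leq\delta$ for every relator $w$, there is a representation $\pi:\Gamma\to U(d')$ with $d\leq d'\leq d+O(\delta^2)$ and $\|u(s)\oplus0-\pi(s)\|=O(\delta)$ for all $s\in\Sigma$.
Dividing by $\sqrt d$ gives the usual normalized form.

The group is \emph{flexibly stable in permutations with linear rate} if the following holds.
Whenever $u:\Sigma\to\Sym(d)$ is such that every relator moves at most $k$ points, there is an action of $\Gamma$ on $d'$ points, with $d\leq d'\leq d+O(k)$, that agrees with each $u(s)$ on all but $O(k)$ points.
Both properties are preserved by Tietze transformations, so they do not depend on the presentation.

Finally, $\Gamma$ is \emph{hyperlinear} if there are maps $u_m:\Gamma\to U(d_m)$ such that $\|u_m(x)u_m(y)-u_m(xy)\|^2/d_m\to0$ for all $x,y$, and $\liminf_m\|u_m(x)-I\|^2/d_m>0$ for all $x\neq1$.
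Sofic groups are hyperlinear.

\begin{theorem}\label{the:stable}
The groups $\St_n(R)$ and $\SL_n(R)$ are flexibly Hilbert--Schmidt stable with linear rate, and flexibly stable in permutations with linear rate.
\end{theorem}

\begin{theorem}\label{the:nonhyp}
The group $\St_n(R)$ is not hyperlinear.
\end{theorem}

We use the following known results.

\begin{proposition}\label{pro:known}\leavevmode
\begin{enumerate}
\itemsep=0pt
\item[(a)] The group with generating set $S$, and with the multiplication tables of the $G_K$ ($K\in\caK$) as relations, is isomorphic to $\St_n(R)$~\cite{Allcock2}.
\item[(b)] The map $\St_n(R)\to\SL_n(R)$ is onto, and its kernel $Z$ is central and isomorphic to $\bbF_q^\times$~\cite{vdK,Weibel}.
\item[(c)] For every finite quotient ring $\overline R$ of $R$, the map $\St_n(\overline R)\to\SL_n(\overline R)$ is an isomorphism~\cite{DS,vdK}.
\item[(d)] $\St_n(R)$ has property (T)~\cite{EJ}.
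Thus, for every vector $v$ in a unitary representation $\pi$, we have $\sup_g\|\pi(g)v-v\|=O(\max_{s\in S}\|\pi(s)v-v\|)$.
\item[(e)] Let $F$ be a finite group and let $\sigma:F\to\Sym(d)$ be such that, for all $x,y$, the permutations $\sigma(x)\sigma(y)$ and $\sigma(xy)$ differ at no more than $k$ points.
Then $F$ has an action on $d'$ points, $d\leq d'\leq d+O(k)$, that agrees with each $\sigma(x)$ on all but $O(k)$ points.
The constants are absolute~\cite{BC}.
\end{enumerate}
\end{proposition}

Part (a) is the affine Curtis--Tits theorem; see also~\cite{AM}.
It says that the Steinberg group of the cyclic diagram $\widetilde A_{n-1}$ over $\bbF_q$, which is $\St_n(R)$, is the direct limit of the groups attached to one or two nodes.
Over $\bbF_q$ these groups are the $G_K$~\cite{Steinberg}.
The block $L_0$ corresponds to the subgroup generated by the elements $x_{n1}(ct)$ and $x_{1n}(ct^{-1})$ with $c\in\bbF_q$.

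For (b) and (c), van der Kallen's stability theorem identifies the kernels with $K_2(R)$ and $K_2(\overline R)$.
We have $K_2(R)\cong\bbF_q^\times$.
The ring $\overline R$ is a product of rings $k[s]/(s^m)$ with $k$ a finite field, and $K_2$ of such a ring vanishes by the theorem of Dennis and Stein.

\begin{lemma}\label{lem:finite}
Every finite-dimensional unitary representation $\pi$ of $\St_n(R)$ has finite image and is trivial on $Z$.
\end{lemma}
\begin{proof}
The matrices $\pi(x_{ij}(a))$, $a\in R$, form an abelian group of unitaries of bounded exponent, so this group is finite.
Hence $\mathfrak a_{ij}=\{a:\pi(x_{ij}(a))=I\}$ is an additive subgroup of finite index in $R$.
For distinct $i,j,k$, the commutator relation gives $\mathfrak a_{ij}R\subseteq\mathfrak a_{ik}$ and $R\mathfrak a_{jk}\subseteq\mathfrak a_{ik}$.
So all the $\mathfrak a_{ij}$ are equal to a single ideal $\mathfrak a$.
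Thus $\pi$ factors through $\St_n(R/\mathfrak a)$, which is $\SL_n(R/\mathfrak a)$ by Proposition~\ref{pro:known}(c).
This group is finite, and $Z$ maps trivially to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:stable}]
By Proposition~\ref{pro:known}(a), Hilbert--Schmidt stability of $\St_n(R)$ is Theorem~\ref{the:main}.
Adding one relator, a generator of $Z$, gives a presentation of $\SL_n(R)$.
The corrected representation satisfies this relator by Lemma~\ref{lem:finite}, so $\SL_n(R)$ is stable too.

Now let $u:S\to\Sym(d)$ violate each relation at no more than $k$ points.
Viewed as a matrix-valued function, $u$ has defect at most $\delta=\sqrt{2k}$.
Let $\pi$ be the representation of dimension $d'$ given by Theorem~\ref{the:main}, and extend $u$ to $d'$ points by adding fixed points.
Then $u(s)\approx\pi(s)$ for all $s\in S$.

Consider the vector $v=\sum_je_j\otimes e_j\otimes e_j$, where $e_1,\ldots,e_{d'}$ is the standard basis.
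It is fixed by every $u(s)^{\otimes3}$.
If one factor of a triple tensor product is a matrix $X$ and the other two are unitary, then the image of $v$ has norm $\|X\|$.
Telescoping gives
\[\|\pi(s)^{\otimes3}v-v\|\leq3\|\pi(s)-u(s)\|=O(\delta).\]
By Proposition~\ref{pro:known}(d), we have $\|U^{\otimes3}v-v\|=O(\delta)$ for every $U$ in the image $F$ of $\pi$.
In other words,
\[
  \sum_j a_j=O(\delta^2),\qquad\text{where }a_j=1-\Re\sum_iU_{ij}^3\geq0 .
\]

Fix $j$, and let $i(j)$ maximize $|U_{ij}|$.
Since $\sum_i|U_{ij}|^2=1$, we have $|U_{i(j)j}|\geq1-a_j$.
To fix the phase, apply the same argument to $v'=\sum_je_j\otimes e_j$.
It gives $\sum_ja'_j=O(\delta^2)$, where $a_j'=1-\Re\sum_iU_{ij}^2\geq0$.
Put $z=U_{i(j)j}$, so that $\sum_{i\neq i(j)}|U_{ij}|^2\leq2a_j$.
Then $\Re z^3\geq1-3a_j$ and $\Re z^2\geq1-a_j'-2a_j$.
Since $|z|\leq1$, both $|z^3-1|^2$ and $|z^2-1|^2$ are $O(a_j+a_j')$.
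The identity $z-1=(z^3-1)-z(z^2-1)$ now gives
\[
  \sum_j\|Ue_j-e_{i(j)}\|^2=O(\delta^2).
\]
All but $O(\delta^2)$ indices $j$ satisfy $\|Ue_j-e_{i(j)}\|<1/2$.
On these indices the map $j\mapsto i(j)$ is injective, because the vectors $Ue_j$ are orthonormal.
Extending it to a permutation gives $\sigma(U)\in\Sym(d')$ with $\sigma(U)\approx U$.

The squared Frobenius distance between two permutation matrices is twice the number of points at which they differ.
So $\sigma$ is multiplicative on $F$ up to $O(k)$ points, and $\sigma(\pi(s))$ differs from $u(s)$ at $O(k)$ points.
By Lemma~\ref{lem:finite}, the group $F$ is a finite quotient of $\SL_n(R)$.
Proposition~\ref{pro:known}(e) gives the required action, for both groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:nonhyp}]
Suppose that maps $u_m:\St_n(R)\to U(d_m)$ witness hyperlinearity.
Their restrictions to $S$ have defect $o(\sqrt{d_m})$.
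Theorem~\ref{the:main} gives representations $\pi_m$, of dimension $(1+o(1))d_m$, with $\|u_m(s)\oplus0-\pi_m(s)\|=o(\sqrt{d_m})$ for all $s\in S$.

Since $q\geq3$, there is an element $z\neq1$ in $Z$.
Writing $z$ as a fixed word over $S$, we get $\|u_m(z)\oplus0-\pi_m(z)\|=o(\sqrt{d_m})$.
By Lemma~\ref{lem:finite}, $\pi_m(z)=I$.
Hence $\|u_m(z)-I\|^2/d_m\to0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\itemsep=0pt

\bibitem{AM} P.~Abramenko and B.~M\"uhlherr. Pr\'esentations de certaines $BN$-paires jumel\'ees comme sommes amalgam\'ees. \emph{C. R. Acad. Sci. Paris}, 325:701--706, 1997.

\bibitem{Allcock2} D.~Allcock. Presentation of affine Kac--Moody groups over rings. \emph{Algebra \& Number Theory}, 10(3):533--556, 2016.

\bibitem{Allcock1} D.~Allcock. Steinberg groups as amalgams. \emph{Algebra \& Number Theory}, 10(8):1791--1843, 2016.

\bibitem{BM} M.~Bafna and D.~Minzer. Characterizing direct product testing via coboundary expansion. In \emph{STOC}, 2024.

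\bibitem{BC} O.~Becker and M.~Chapman. Stability of approximate group actions: uniform and probabilistic. \emph{J. Eur. Math. Soc.}, 25, 2023.

\bibitem{BL} O.~Becker and A.~Lubotzky. Group stability and property (T). \emph{J. Funct. Anal.}, 278(1), 2020.

\bibitem{BLM} O.~Becker, A.~Lubotzky, and J.~Mosheiff. Testability in group theory. \emph{Israel J. Math.}, 256, 2023.

\bibitem{BCLR} M.~Ben-Or, D.~Coppersmith, M.~Luby, and R.~Rubinfeld. Non-abelian homomorphism testing, and distributions close to their self-convolutions. \emph{Random Structures \& Algorithms}, 32(1):49--70, 2008.

\bibitem{BLR} M.~Blum, M.~Luby, and R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.}, 47(3):549--595, 1993.

\bibitem{BB} L.~Bowen and P.~Burton. Flexible stability and nonsoficity. \emph{Trans. Amer. Math. Soc.}, 373, 2020.

\bibitem{CL} M.~Chapman and A.~Lubotzky. Stability of homomorphisms, coverings and cocycles, I and II. arXiv:2310.17474 and arXiv:2311.06706.

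\bibitem{CVY} M.~Chapman, T.~Vidick, and H.~Yuen. Efficiently stable presentations from error-correcting codes. \emph{Discrete Analysis}, 2026:1.

\bibitem{Connes} A.~Connes. Classification of injective factors. \emph{Ann. of Math.}, 104:73--115, 1976.

\bibitem{DGLT} M.~De~Chiffre, L.~Glebsky, A.~Lubotzky, and A.~Thom. Stability, cohomology vanishing, and nonapproximable groups. \emph{Forum Math. Sigma}, 8:e18, 2020.

\bibitem{Deligne} P.~Deligne. Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques. \emph{C. R. Acad. Sci. Paris}, 287:A203--A208, 1978.

\bibitem{DS} R.~K. Dennis and M.~R. Stein. $K_2$ of discrete valuation rings. \emph{Adv. Math.}, 18:182--238, 1975.

\bibitem{DD2} Y.~Dikstein and I.~Dinur. Agreement theorems for high dimensional expanders in the low acceptance regime: the role of covers. In \emph{STOC}, 2024.

\bibitem{DD} Y.~Dikstein and I.~Dinur. Coboundary and cosystolic expansion without dependence on dimension or degree. In \emph{APPROX/RANDOM}, 2024.

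\bibitem{Dogon} A.~Dogon. Flexible Hilbert--Schmidt stability versus hyperlinearity for property (T) groups. \emph{Math. Z.}, 305, 2023.

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz. Cohomology of buildings and of their automorphism groups. \emph{Invent. Math.}, 150:579--627, 2002.

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain. Property (T) for noncommutative universal lattices. \emph{Invent. Math.}, 179:303--347, 2010.

\bibitem{EK} S.~Evra and T.~Kaufman. Bounded degree cosystolic expanders of every dimension. In \emph{STOC}, 2016.

\bibitem{FW} F.~Fournier-Facio and R.~Willett. The local lifting property, property FD, and stability of approximate representations. arXiv:2603.18456, 2026.

\bibitem{GT} L.~Gohla and A.~Thom. High-dimensional expansion and soficity of groups. arXiv:2403.09582, 2024.

\bibitem{GH} W.~T. Gowers and O.~Hatami. Inverse and stability theorems for approximate representations of finite groups. \emph{Sb. Math.}, 208(12):1784--1817, 2017.

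\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383, 2020.

\bibitem{vdK} W.~van~der Kallen. Injective stability for $K_2$. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 9:503--515, 1976.

\bibitem{Kazhdan} D.~Kazhdan. On $\varepsilon$-representations. \emph{Israel J. Math.}, 43:315--323, 1982.

\bibitem{OY} K.~Oono and Y.~Yoshida. Testing properties of functions on finite groups. \emph{Random Structures \& Algorithms}, 49(3):579--598, 2016.

\bibitem{Steinberg} R.~Steinberg. \emph{Lectures on Chevalley Groups}. Yale University, 1968.

\bibitem{Tits} J.~Tits. \emph{Buildings of Spherical Type and Finite BN-Pairs}. Lecture Notes in Mathematics 386. Springer, 1974.

\bibitem{Weibel} C.~Weibel. \emph{The $K$-book: An Introduction to Algebraic $K$-theory}. American Mathematical Society, 2013.

\end{thebibliography}

\end{document}
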